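\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\les{\lesssim}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

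\title[Universal fluctuations in two dimensions]{Universal fluctuations in two dimensional homogenization with a random drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the homogenization error for a random walk on $\Z^2$ in a weak, isotropic, i.i.d.\ environment. Unless the walk is a martingale, the error has order $|\log\eps|^{-1/2}$, and after rescaling it converges to the solution of a heat equation driven by additive spatial white noise. The strength of the noise is universal: once time is normalized, it depends neither on the law nor on the size of the disorder. The local fluctuations are of a different kind. The Green function of a ball of radius $L$ is asymptotically log-normal with typical size $(\log L)^{-1+o(1)}$, again with universal constants. As a consequence, the environment seen from the particle has no invariant density.
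\end{abstract}
\maketitle

\section{Introduction}

This paper is about the lattice equation
\begin{equation}\label{eq:main}
U(j+1,x)=\sum_{|e|=1}\omega(x,e)U(j,x+e),\qquad U(0,x)=f(\eps x),\quad x\in\Z^2.
\end{equation}
Here $f\in C_c^\infty(\R^2)$, and the $\omega(x,\cdot)$ are i.i.d.\ probability vectors, close to uniform and isotropic in law. We put $u_\eps(t,x)=U([t/\eps^2],[x/\eps])$. Equation \eqref{eq:main} is the backward equation of the random walk in random environment. Its continuous counterpart is
\begin{equation}\label{eq:cont}
\partial_tu_\eps=\frac12\Delta u_\eps+\frac1\eps\tilde b(\frac x\eps)\cdot\nabla u_\eps,
\end{equation}
with a short range drift $\tilde b$ that is neither a gradient nor divergence free.

We want the size and the law of $u_\eps-u_{\hom}$, where $u_{\hom}$ solves a heat equation. For operators in divergence form this is well understood. Gu \cite{Gu} proved in $d=1$ that $\eps^{-1/2}(u_\eps-u_{\hom})$ converges to the solution of an SPDE with additive white noise. Analogous results hold in higher dimensions at order $\eps^{d/2}$ \cite{GM,AKM,DGO}. They all say that on large scales the medium acts as its homogenized value plus a small white noise. There are three obstacles to such a description of \eqref{eq:main}.

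(i) The theory in divergence form rests on correctors and on an explicit invariant measure for the environmental process. Neither is available here. Even the leading order needs the multiscale methods of Bricmont and Kupiainen \cite{BK}, Sznitman and Zeitouni \cite{SZ}, or Bolthausen and Zeitouni \cite{BZ}. These papers assume $d\ge3$ and do not identify fluctuations.

(ii) The drift in \eqref{eq:cont} behaves like $\eps^{(d-2)/2}$ times a white noise, so in $d=2$ rescaling does not weaken it. Formal expansions by Derrida and Luck \cite{DL} and Fisher \cite{F} predict that a nonlinear effect makes the effective disorder decay logarithmically; see also the lectures \cite{Bol}. Critical drifts have been analyzed rigorously when they are divergence free \cite{CHT,ABK1} or gradients \cite{ABK2}. In both cases the invariant measure is explicit.

(iii) Local and global fluctuations can be quite different, a point stressed in \cite{Gu}. In divergence form the local ones are carried by a stationary field. It is not clear what should replace that field here.

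We answer both the global and the local question for weak disorder. Globally, $|\log\eps|^{1/2}(u_\eps-u_{\hom})$ converges to the solution of
\[
\partial_tv=\frac12\bar a\Delta v+\sqrt\pi\,\bar a\,\dot\W\cdot\nabla u_{\hom}.
\]
In \cite{Gu,GM,DGO} the covariance of the noise is a new parameter of the medium. Here there is no new parameter. Locally, the Green function does not homogenize at all. Its logarithm behaves like a Brownian motion with drift in the time variable $\log\log(1/\eps)$.

The proof is a renormalization argument, and no homogenization result is assumed. We borrow from \cite{BZ} the idea of coarse graining by smoothed exit distributions, and from \cite{SZ} the idea of comparing kernels on H\"older spaces. We work with a fixed ratio of scales and propagate a moment bound, which leaves only one direction that does not contract. The flow in that direction is read off from exact invariants of a periodized medium, by a rigorous version of the expansion in \cite{DL}. Traps are handled separately by planar percolation.

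Some notation. Probability and expectation over $\omega$ are $\P,\E$, and $\|\cdot\|_p$ is the norm of $L^p(\P)$. For the walk $X$ started at $x$ in a fixed environment we use $\sP_x,\sE_x$. Balls $B(x,r)$ are closed and $B_r=B(0,r)$. The ratio of scales $M$ is a large fixed multiple of $32$. Constants $c_0,C_0$ are absolute, and $a\les b$ means $a\le C_0(\log M)^{C_0}b$. Constants $c,C$ may depend on $M$. In asymptotic statements they may also depend on the law of $\omega$ and on $f,t$.

Section~\ref{s:re} states the results. Section~\ref{s:rg} estimates one renormalization step, Section~\ref{s:flow} computes the flow of the disorder, and Section~\ref{s:time} deals with time. The two theorems are proved in Sections~\ref{s:loc} and~\ref{s:wc}. Section~\ref{s:dis} contains the corollary and some comments. Estimates on simple random walk are in Appendix~\ref{s:lem}.

\section{Setup and main results}\label{s:re}

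We assume the following.

(i) The probability vectors $\omega(x,\cdot)$, $x\in\Z^2$, are i.i.d., and $|\omega(x,e)-\frac14|\le\lambda$.

(ii) The law of $\omega(0,\cdot)$ is invariant under rotation by $\pi/2$.

(iii) The local drift $\sum_e\omega(0,e)e$ is not almost surely zero.

Throughout, $\lambda\le\lambda_0$, where $\lambda_0>0$ is an absolute constant chosen after $M$.

\begin{thm}\label{t:global}
There is $\bar a>0$, depending on the law of $\omega$, with the following property. Let $\partial_tu_{\hom}=\frac12\bar a\Delta u_{\hom}$ with $u_{\hom}(0,\cdot)=f$. Let $v$ be the mild solution of
\begin{equation}\label{eq:spde}
\partial_tv=\frac12\bar a\Delta v+\sqrt\pi\,\bar a\,\dot\W\cdot\nabla u_{\hom},\qquad v(0,\cdot)=0,
\end{equation}
where $\dot\W$ is a standard $\R^2$-valued spatial white noise. Then $v_\eps=|\log\eps|^{1/2}(u_\eps-u_{\hom})$ converges to $v$ as $\eps\to0$, in two senses:

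(i) the finite dimensional distributions in $(t,x)$ converge;

(ii) $\int v_\eps(t,x)\phi(x)dx\Rightarrow\int v(t,x)\phi(x)dx$ for each $t$ and $\phi\in C_c^\infty(\R^2)$.
\end{thm}

Let $\sG_L(x,y)$ be the expected number of visits to $y$ under $\sP_x$ before the walk leaves $B_L$. For simple random walk, $\sG_L(x,0)$ is of order one when $|x|\asymp L$, and $\sG_L(0,0)$ is of order $\log L$. Arbitrarily weak disorder changes both facts.

\begin{thm}\label{t:local}
Fix $a\in(0,\frac12)$, and let $x_L\in\Z^2$ satisfy $aL\le|x_L|\le L/2$; it may depend on $\omega$. As $L\to\infty$,
\[
\frac{\big(\log\sG_L(x_L,0)+\log\log L,\ \log\sG_L(0,0)\big)}{\sqrt{2\log\log L}}\Rightarrow\Big(W_1,\ \max_{0\le s\le1}W_s\Big),
\]
where $W$ is a standard one dimensional Brownian motion.
\end{thm}

\begin{cor}\label{c:inv}
The environment seen from the particle has no invariant probability measure that is absolutely continuous with respect to $\P$.
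\end{cor}

\begin{rem}
Assumption (iii) is necessary. Without it the walk is a martingale, the coupling $g_n$ defined below vanishes, and our proof gives $v_\eps\to0$.
\end{rem}

\section{Renormalization}\label{s:rg}

\subsection{Coarse grained steps}

A step of level $0$ is a step of the walk. At level $n$ we measure lengths in units of $M^n$. The walk then lives on $\Lambda_n=M^{-n}\Z^2$, and we write $\int F=M^{-2n}\sum_{\Lambda_n}F$. Let $\rho$ be the probability density on $\Lambda_n$ proportional to $(1-8|c|/M)_+$, and let
\[
\chi_c(y)=\min\{1,(M/2+1-|y-c|)_+\}.
\]
To make a step of level $n+1$ from $x$, draw a center $c$ with density $\rho(c-x)$. Then make steps of level $n$, continuing from each position $y$ with probability $\chi_c(y)$ and stopping otherwise. By induction, during a step of any level the walk stays within distance $1$ of its starting point and ends at distance at least $1/4$, in the units of that level.

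Let $P_n$ be the transition kernel of level $n$, let $\Pi_n$ be the same kernel for simple random walk, and let $K_n=P_n-\Pi_n$. The kernel $\Pi_n$ is a convolution with the symmetries of the square. Its covariance is $2D_nI$ with $D_n\in[\frac1{64},\frac14]$. We usually drop $n$. A prime refers to level $n+1$, and a bar on an operator refers to simple random walk.

Let $w=H_cf$ and $u=G_cF$ solve
\[
w=\chi_cPw+(1-\chi_c)f,\qquad u=\chi_c(Pu+F).
\]
We omit $c$ when $c=0$, and write $H^\varrho,G^\varrho$ when the radius $M/2$ is replaced by $\varrho$. Then
\[
P'f(x/M)=\int\rho(c-x)H_c[f(\cdot/M)](x)dc.
\]
The expected sum of $F$ along a step of level $n+1$ is
\[
\cT F(x/M)=\int\rho(c-x)G_cF(x)dc.
\]
The definitions give
\begin{equation}\label{eq:cob}
\cT(1-P)\psi=(1-P')[\psi(M\cdot)],
\end{equation}
\begin{equation}\label{eq:res}
H-\bar H=\bar GKH,\qquad G-\bar G=\bar GKG.
\end{equation}

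Fix $\alpha=1/6$, $p=10^7$ and $q=10^5$. For functions on $\Lambda_n$ put
\[
\|f\|_V=\sup_V|f|+\sup_{x,y\in V,\ 0<|x-y|\le1}\frac{|f(x)-f(y)|}{|x-y|^\alpha},\qquad\|f\|=\|f\|_{\R^2}.
\]
For $z\in\Z^2$ put $|f|_z=\|f\|_{B(z,2)}$ and
\[
|K|_z=\sup_{\|f\|\le1}|Kf|_z,\qquad s_z=\sup_{|f|\le1}|Pf|_z,\qquad k_z=|K|_z+(s_z-2\log^4M)_+.
\]
An upper star, as in $k^*$, denotes the maximum over $|z|\le10M$. The variable $k_z$ depends on the environment in $B(z,3)$. Since $K1=0$, we have $|Kf|_z\le C_0|K|_z\|f-c\|_{B(z,4)}$ for every constant $c$.

The first two moments of $K$ are
\[
b(x)=\sum_yK(x,y)(y-x),\qquad Q(x)=\frac12\sum_yK(x,y)(y-x)^{\otimes2}.
\]
By symmetry $\E b=0$, the matrix $\E Q$ is scalar, and
\[
\int\E\{b(0)\otimes b(x)\}dx=D^2gI
\]
for a number $g=g_n\ge0$. This is the \emph{coupling constant}. We also track
\[
\delta=\|k_0\|_p,\qquad\mu=|\E K|_0,\qquad\kappa=\sup|\E\,T(K-\E K,K-\E K,K-\E K)|.
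\]
The supremum is over $z_1,z_2,z_3\in\Z^2$ and trilinear forms with $|T(K^1,K^2,K^3)|\le\prod_i|K^i|_{z_i}$. Put $e=\delta^4+\mu\delta^2+\kappa$. Then every bounded local cubic form in $K$ has expectation $O(e)$. Clearly $g\le C_0\delta^2$ and $\delta_0\le C_0\lambda$, and $e\le C_0\delta^3$ when $\delta\le1$.

\begin{prop}\label{p:step}
If $\delta$ is small enough, depending on $M$, then
\[
\delta'\le M^{-1/8}\delta+C\sqrt g,\qquad\mu'\le\tfrac14\mu+C\delta^2,\qquad\kappa'\le\tfrac14\kappa+C\delta^4.
\]
\end{prop}

\subsection{The linear part}

Let $\|u\|_*=\|u(M\cdot)\|_{B_{1/5}}$. Since $\rho$ is Lipschitz on scale $M$ and supported in $B_{M/8}$, we can bound $|K'|_0$ and $s_0'$ by bounding $\|(H_c-\bar H_c)f\|_*$ and $\|H_cf\|_*$, recentered at $c$, uniformly in the center $c$. We take $c=0$ in the notation. Put
\[
d(y)=\max\{1,M/2-|y|\},\qquad\nu(y)=M^{-\alpha}d(y)^{\alpha-1}.
\]
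The equation for $\bar GF$ and Lemmas~\ref{l:smooth} and~\ref{l:green} give
\begin{equation}\label{eq:G1}
\|\bar GF\|\les M^2\|F\|,\qquad\|\bar GF\|_*\les M^\alpha\Big(\sup_{B_{M/4}}|\bar GF|+\|F\|_{B_{M/4}}\Big).
\end{equation}
By Lemma~\ref{l:smooth}(b), the factor $M^\alpha$ can be dropped if $F=0$ on $B_{M/4}$. With Lemma~\ref{l:green}(a) it follows that
\begin{equation}\label{eq:G2}
\|\bar GF\|_*\les M^{\alpha-1}\|F\|/\nu(z)\qquad\text{if $F$ is supported in }B(z,20).
\end{equation}

If $k^*\le M^{-10}$, iterating \eqref{eq:res} gives convergent power series in $K$. The linear part $\cL K$ of $K'$ is obtained by replacing $H_c-\bar H_c$ by $\bar G_cK\bar H_c$. By \eqref{eq:G1},
\begin{equation}\label{eq:neu}
|K'-\cL K|_0\le M^5(k^*)^2\qquad\text{if }k^*\le M^{-10}.
\end{equation}

\begin{lem}\label{l:lin}
(a) $\||\cL K|_0\|_p\les M^{-1/7}\delta+M\sqrt g$ and $|\cL\E K|_0\les M^{-1/7}\mu$.

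(b) $\cL=\sum_z\cL_z$, where $|\cL_zK|_0\les M^{\alpha-1}|K|_z1_{|z|\le3M}$.

(c) If $h$ is a centered stationary field with range of dependence $2$, then $\||\bar\cT h|_0\|_q\les M^{3/2}\||h|_0\|_q$.
\end{lem}

\begin{proof}
For (b), split the rows of $K$ by a partition of unity on the unit scale, and use \eqref{eq:G2} and Lemma~\ref{l:green}(b).

For a field $F$ and dyadic $r\in[1,M]$, let $Y_r(F)=\sup|\int\phi F|$. The supremum is over $\phi$ supported in a ball of radius $r$ centered in $B_{3M}$, with $|\nabla^j\phi|\le r^{-j}$ for $j\le10$. For one such $\phi$, the second cumulant of $\int\phi b_i$ is $O(r^2g+r\delta^2)$, and the $j$-th is $O(r^2\delta^j)$ for $3\le j\le p$. To pass to the supremum, cover $B_{5M}$ by $O(M^2)$ squares of side comparable to $r$, and expand $\phi$ in a Fourier series times a fixed cutoff on one of them. The coefficients decay like the tenth power of the frequency. This gives
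\[
\|Y_r(b)\|_p\les M^{2/p}(r\sqrt g+r^{2/3}\delta),\qquad\|Y_r(Q-\E Q)\|_p\les M^{2/p}r\delta.
\]
So $V_r=r^{-1}Y_r(b)+r^{-2}Y_r(Q-\E Q)+r^{-1}k^*$ satisfies $\|V_r\|_p\les M^{2/p}(\sqrt g+r^{-1/3}\delta)$.

Let $\|f(M\cdot)\|\le1$, $\bar w=\bar Hf$ and $|x|\le M/4$. We split $\bar GK\bar w(x)=\int\Gamma(x,y)K\bar w(y)dy$ by a smooth Whitney partition. Its pieces live on balls $B(y,r)$, with $r$ a small multiple of $\min\{d(y),|x-y|\}$, or $r=1$ if that is smaller. For each $r$ there are $O(M/r)$ balls with $d=d(y)\asymp r$, and $O(1)$ others, which have $d\asymp M$.

On each ball we replace $\Gamma(x,\cdot)$ and $\bar w$ by the smooth functions of Lemma~\ref{l:smooth}(b), on scales $r$ and $d$ respectively. By Lemma~\ref{l:green}, the first has size $\les d/M$ and the second has oscillation $\les(d/M)^\alpha$. We expand
\[
K\tilde w=b\cdot\nabla\tilde w+(Q-\E Q):\nabla^2\tilde w+\E Q_{11}\Delta\tilde w+O(k^*|\nabla^3\tilde w|).
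\]
The term with $\Delta\tilde w$ obeys the same bound as the remainder, with $\delta$ in place of $k^*$. We absorb it by adding $\delta/r$ to $V_r$. Thus the ball contributes $\les(d/M)^{1+\alpha}(r/d)V_r$. For $r=1$ this bound follows directly from Lemma~\ref{l:green}.

Now cut $K\bar w$ smoothly into a part supported in $B_{M/3}$ and a part vanishing on $B_{M/4}$. Only the first part pays the factor $M^\alpha$ in \eqref{eq:G1}. Hence
\[
|\cL K|_0\les\sum_r\big((r/M)^\alpha+rM^{\alpha-1}\big)V_r.
\]
This gives the first bound of (a). The second is the same estimate for the deterministic kernel $\E K$, which has no drift. For (c), the same partition gives $\sup_{B_{M/4}}|\bar Gh|\les\sum_r(Y_r(h)+|h|^*)$. This is $\les M^{1+2/q}\||h|_0\|_q$ in $L^q$, and \eqref{eq:G1} applies.
\end{proof}

\subsection{Large fields}

A single bad box does little harm, however bad it is, because the walk cannot be displaced by more than the size of the box while crossing it.

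\begin{lem}\label{l:defect}
For every environment,
\[
k_0'\le|\cL K|_0+M^{-1/3}k^*+C\sum_{|z|,|z'|\le10M,\ |z-z'|>6}k_zk_{z'}.
\]
\end{lem}

\begin{proof}
Let $k^*$ be attained at $z_0$. In the first two steps we assume $k_z\le M^{-10}$ for $|z-z_0|>6$. The radius $r_*$ is that of Lemma~\ref{l:bar}.

\emph{Step 1.} Let $\varrho\le M/2$, $\|f\|\le M$ and $\bar w=\bar H^\varrho f$. Suppose that on $B(z_0,11r_*)$ the values of $\bar w$, and the values of $f$ where stopping is possible, lie in an interval of length $\nu$. We claim that
\begin{equation}\label{eq:sup}
|H^\varrho f-\bar w|\les\nu+M^{-2}.
\end{equation}
Run the $P$-chain. An excursion begins when it is in $B(z_0,r_*)$, and ends when it leaves $B(z_0,10r_*)$ or is stopped. By the submartingale $\phi_+(\cdot-z_0)$ of Lemma~\ref{l:bar}, each excursion is the last with conditional probability at least $c_0/\log M$. By the submartingale $|y|^2$, each gap between excursions has at most $C_0M^2$ steps on average. Follow $\bar w$ along the chain, replacing it by $f$ upon stopping. It changes by at most $\nu$ in an excursion. In a gap its mean increment is at most $|K\bar w|\les M^{-9}$. This proves \eqref{eq:sup}.

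\emph{Step 2.} Let $|f|\le1$ and $w=Hf$, so that $w=Pw$ on $B_{M/2}$. Choose $\varrho\in\{M/4,M/3\}$ with $||z_0|-\varrho|\ge M/24$. Let $\tilde f$ be $w$ cut off to a neighborhood of the circle of radius $\varrho$. Then $\|\tilde f\|\les1$ and $w=H^\varrho\tilde f$ on $B_\varrho$. By \eqref{eq:sup} and Lemma~\ref{l:smooth}(b), on $B_{0.9\varrho}$ the function $w$ differs by $\les M^{-1}$ from a function with Lipschitz constant $C_0M^{-1}\log^3M$. Using $w=Pw$ again, its H\"older seminorm at distances below $1$ is $\les s^*/M$. Hence $s_0'\le\log^4M+M^{-1/2}s^*$, and
\[
(s_0'-2\log^4M)_+\le M^{-1/2}k^*.
\]

\emph{Step 3.} If $k^*\le M^{-10}$, the lemma follows from Step 2 and \eqref{eq:neu}.

Next let $k^*>M^{-10}$, and $k_z\le M^{-20}$ for $|z-z_0|>6$. Take $\|f(M\cdot)\|\le1$, $w=Hf$, $\bar w=\bar Hf$, $c=\bar w(z_0)$ and $\nu=\nu(z_0)$. By \eqref{eq:sup} and Lemma~\ref{l:green}(b), $|w-c|\les\nu$ on $B(z_0,40)$. The equation for $w$ then gives $\|w-c\|_{B(z_0,30)}\les(1+k^*)\nu$. We estimate $Kw$ either by $|K|_z$ or as $P(w-c)-\Pi(w-c)$, and obtain
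\[
\|Kw\|_{B(z_0,20)}\les\min\{k^*,1\}(1+k^*)\nu\le2k^*\nu.
\]
Outside $B(z_0,10)$, the norm of $Kw$ is $\les M^{-20}(1+k^*)$. So \eqref{eq:res}, \eqref{eq:G1} and \eqref{eq:G2} give $\|w-\bar w\|_*\les M^{\alpha-1}k^*$. With Step 2 this settles the case.

In the remaining case, $k_{z_0}$ and some $k_z$ with $|z-z_0|>6$ both exceed $M^{-20}$. The identity $w=Pw$ always gives $k_0'\le C(1+k^*)$, and this is at most $Ck_{z_0}k_z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:step}]
We have $\|k^*\|_p\le C_0M^{2/p}\delta$, and $\|k_zk_{z'}\|_p=\delta^2$ for $|z-z'|>6$ by independence. So Lemmas~\ref{l:lin}(a) and~\ref{l:defect} give the first bound. Since $\P(k^*>M^{-10})\le C\delta^p$, H\"older's inequality and \eqref{eq:neu} give
\[
\||K'-\cL K|_0\|_{p/2}\le C\delta^2.
\]
The bound on $\mu'$ follows from Lemma~\ref{l:lin}(a). For $\kappa'$, replace $K'$ by $\sum_z\cL_zK$ in the three arguments, at a cost $C\delta^4$. By independence only $O(M^2)$ triples contribute. Their sum is $\les M^{2+3(\alpha-1)}\kappa=M^{-1/2}\kappa$.
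\end{proof}

\section{The flow of the coupling constant}\label{s:flow}

\begin{prop}\label{p:flow}
We have $\delta_n\le C\lambda$ for all $n$, and one of the following holds.

(I) $\delta_n\le C\lambda M^{-n/9}$ for all $n$.

(II) $\delta_n\le C\sqrt{g_n}$ for large $n$, and $g_n=\dfrac{4\pi}{n\log M}\big(1+O(1/\log n)\big)$.
\end{prop}

Alternative (I) is excluded in Proposition~\ref{p:nondeg}. In both cases, Proposition~\ref{p:step} gives
\begin{equation}\label{eq:sizes}
\delta_n=O(n^{-1/2}),\qquad\mu_n=O(n^{-1}).
\end{equation}

\subsection{Invariants on a torus}

Let $R\ge R_0:=M^4$ be an integer. Let $K$ be any $R$-periodic kernel of range $1$ with $K1=0$ and $\max_z|K|_z\le R^{-C}$, and let $P=\Pi+K$. We write $\av\cdot$ for the average over the torus. Let $S$ be the inverse of $1-\Pi$ on functions of mean zero, with $S1=0$. By Lemma~\ref{l:smooth}(a), its operator norm for $\|\cdot\|$ is at most $R^C$. The functions of $K$ defined below are analytic and bounded by $R^C$, so Cauchy's estimates control their Taylor remainders.

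The invariant measure of $P$ is
\[
m(F)=\sum_{j\ge0}\av{(KS)^jF}.
\]
Indeed $1-P=(1-KS)(1-\Pi)$, so $m(F)=0$ exactly when $F$ is in the range of $1-P$. If $M$ divides $R$, then $K'$ has period $R/M$, and \eqref{eq:cob} shows that
\begin{equation}\label{eq:ratio}
\frac{m'(\cT F_1)}{m'(\cT F_2)}=\frac{m(F_1)}{m(F_2)}.
\end{equation}

Let $\Pi_t=e^{-tx_1}\Pi e^{tx_1}$ and $K_t=e^{-tx_1}Ke^{tx_1}$, and define $S_t$ from $\Pi_t$. Put
\[
\Sigma(t)=\Pi_t1-1+\sum_{j\ge0}\av{K_t(S_tK_t)^j1}=\sum_{j\ge1}\Sigma_jt^j.
\]
For $|t|\le R^{-C}$, a Schur complement shows that $\Sigma(t)=0$ exactly when there is a $P$-harmonic function $e^{tx_1}\phi$ with $\phi\ne0$ periodic. When $K=0$ we have $\Sigma(t)=Dt^2+O(t^4)$. So $\Sigma(t)/t$ has a unique small zero $\theta=\theta(K)$, and
\begin{equation}\label{eq:theta}
\Sigma_1=m(b_1)=-\theta\sd,\qquad\sd:=\sum_{j\ge2}\Sigma_j\theta^{j-2}.
\end{equation}
One may think of $\sd$ as a diffusivity, and of $-\theta$ as velocity divided by diffusivity.

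By \eqref{eq:cob}, harmonic functions remain harmonic at the next level, and $\cT b_1=Mb_1'$. Together with \eqref{eq:ratio}, this gives, for periodic $\tau$ close to a positive constant,
\begin{equation}\label{eq:invar}
\theta'=M\theta,\qquad\frac{\sd'}{m'(M^{-2}\cT\tau)}=\frac{\sd}{m(\tau)}.
\end{equation}
This holds first when $\theta\ne0$, and then for all $K$ by continuity.

\subsection{Expansion to fourth order}

Replace $\omega$ by the periodic extension of its restriction to a square of side $RM^n$. Then $K=K_n$ is stationary on the torus, with the same local law and the same range of dependence as before. Let $F_R(n)$ be the expectation of the Taylor polynomial of degree four of $R^2\theta^2$, evaluated at $K_n$.

\begin{lem}\label{l:loop}
$\big|F_R(n)-g+\frac{g^2}{4\pi}\log R\big|\le Ce+R^C\delta e$, with $C$ independent of $R$ and $n$.
\end{lem}

\begin{proof}
Terms of degree five or more contribute $R^C\delta^5$ and will be ignored. Write
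\[
S=S^{\rm loc}(1-\av\cdot)+S^{\rm far},\qquad S^{\rm loc}=1+\Pi+\dots+\Pi^9.
\]
The symbol of $S^{\rm far}$ is $\gamma=\hat\Pi^{10}/(1-\hat\Pi)$. Near the origin, $\gamma=(D|\xi|^2)^{-1}+O(1)$, and this expansion can be differentiated. By Lemma~\ref{l:smooth}(a), $|\gamma|+|\nabla\gamma|\le C|\xi|^{-9}$ for $|\xi|\ge1$. Sums below are over nonzero frequencies $\xi\in\frac{2\pi}R\Z^2$ in $[-\pi M^n,\pi M^n)^2$. With $w(\xi)=|\xi|^{-1}(1+|\xi|)^{-7}$,
\begin{equation}\label{eq:sums}
R^{-2}\sum w\le C,\qquad R^{-2}\sum_{|\xi|\le1}\frac{\xi_i^2}{|\xi|^4}=\frac{\log R}{4\pi}+O(1).
\end{equation}
The symbol of $K$ is $\sigma(x,\eta)=\sum_yK(x,y)e^{i\eta\cdot(y-x)}$. In $L^p$ it is $O(\delta|\eta|)$, and it equals $i\eta\cdot b(x)+O(\delta|\eta|^2)$. A hat denotes the Fourier coefficient $\av{e^{-i\xi\cdot x}\,\cdot}$ in the variable $x$. A joint cumulant of $j$ such coefficients vanishes unless their frequencies add up to zero. It then equals $R^{-2(j-1)}$ times the integral of a cumulant over a bounded set.

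\emph{The numerator.} Put $\tilde K=K+KS^{\rm loc}K+KS^{\rm loc}KS^{\rm loc}K$. Up to terms of degree four,
\[
\Sigma_1=v_1+v_2+v_3,\qquad v_j=\av{(\tilde KS^{\rm far})^{j-1}\tilde Kx_1}.
\]
The kernel $\tilde K$ is local and isotropic. Its size is $O(\delta)$, its mean is $O(\mu+\delta^2)$, its third cumulants are $O(e)$, and its coupling is $g+O(e)$. In this part of the proof, $b$ and $\sigma$ refer to $\tilde K$. Then $v_1=\hat b_1(0)$ and
\[
v_2=\sum_\xi\hat\sigma(-\xi,\xi)\gamma(\xi)\hat b_1(\xi),\qquad
v_3=\sum_{\xi,\eta}\hat\sigma(-\xi,\xi)\gamma(\xi)\hat\sigma(\xi-\eta,\eta)\gamma(\eta)\hat b_1(\eta).
\]
First, $R^2\E v_1^2=D^2g+O(e)$. Next, $\E v_1v_2$ is a sum of third cumulants, so $R^2\E v_1v_2=O(e)$ by \eqref{eq:sums}. In $\E v_2^2$ and $\E v_1v_3$, fourth cumulants contribute $O(R^{-6}(\sum w)^2\delta^4)=O(R^{-2}\delta^4)$. The only factor with nonzero mean is $\hat\sigma(0,\eta)$, and its mean contributes $R^C\delta e$.

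It remains to sum the pairings. We have $\E v_2=0$, since rotation by $\pi$ changes the sign of $v_2$. We use
\[
R^2\E\{\hat b_i(\xi)\hat b_j(-\xi)\}=D^2g\delta_{ij}+O(e+\delta^2|\xi|).
\]
In $\E v_2^2$, pairing $\hat\sigma$ with $\hat\sigma$ gives a factor $|\xi|^2$, and the crossed pairing gives $(i\xi_1)^2$. In $\E v_1v_3$, the factor $v_1$ must pair with the middle factor of $v_3$. This forces $\xi=\eta$ and gives $(i\xi_1)^2$. Up to admissible errors,
\[
R^2\E\{v_2^2+2v_1v_3\}=\frac{D^2g^2}{R^2}\sum_{|\xi|\le1}\frac{\xi_2^2-2\xi_1^2}{|\xi|^4}=-\frac{D^2g^2}{4\pi}\log R.
\]

\emph{The denominator.} Write $\sd=D+\sd_1+\sd_2+\cdots$ by degree in $K$. Then $\sd_1=\av{Q_{11}}$. The term $\sd_2$ consists of the average of a local quadratic form, finitely many products of two averages, and
\begin{equation}\label{eq:d2}
\sum_\xi\Big(\gamma(\xi)\hat\sigma(-\xi,\xi)\hat Q_{11}(\xi)-i\partial_{\eta_1}\big[\gamma(\eta)\hat\sigma(-\xi,\eta)\big]_{\eta=\xi}\hat b_1(\xi)\Big).
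\end{equation}
Up to terms with coefficients $O(w(\xi))$, the summand is
\begin{equation}\label{eq:sing}
1_{|\xi|\le1}D^{-1}\sum_j\partial_1(\xi_j/|\xi|^2)\,\hat b_j(-\xi)\hat b_1(\xi).
\end{equation}
Both functions $\partial_1(\xi_j/|\xi|^2)$ change sign under rotation by $\pi/2$, so they sum to zero. Hence \eqref{eq:d2} has mean $O(\delta^2)$. Its variance is $O(\delta^4)$, because $R^{-4}\sum|\xi|^{-4}\le C$. Thus $\|\sd_2\|_2\le C\delta^2$.

We also have $\|v_1\|_4\le C\delta/R$, $\|v_2\|_2\le C\delta^2\sqrt{\log R}/R$, $\|\sd_1\|_4\le C(\delta/R+\mu)$ and $R^2\E v_1^2\sd_1=O(e)$. So replacing $\sd$ by $D$ in $\theta^2=\Sigma_1^2/\sd^2$ makes an admissible error.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:flow}]
Let $R=R_0M^N$. By \eqref{eq:invar}, the product of $\theta$ and the period is the same at levels $n$ and $n+N$, provided $\max_zk_z\le R^{-C}$ at level $n$. This condition fails with probability at most $R^C\delta_n^p$. Hence $|F_R(n)-F_{R_0}(n+N)|\le R^C\delta_n^5$. With $\beta=\log M/4\pi$, Lemma~\ref{l:loop} gives
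\begin{equation}\label{eq:Nstep}
|g_{n+N}-g_n+\beta Ng_n^2|\le C(e_n+e_{n+N})\qquad\text{whenever }M^{CN}\delta_n\le1,
\end{equation}
with $C$ independent of $N$. In particular $|g_{n+1}-g_n|\le C\delta_n^3$.

Let $C_1$ be $M^{1/8}$ times the constant in Proposition~\ref{p:step}. While $\delta_n\ge C_1\sqrt{g_n}$, we have $\delta_{n+1}\le2M^{-1/8}\delta_n$. If this lasts forever, (I) holds. Otherwise let $n_0$ be the first level with $\delta_n<C_1\sqrt{g_n}$.

As long as $g_n\le3g_{n_0}$, this inequality propagates, because it implies $g_{n+1}/g_n=1+O(\lambda)$. Induction in Proposition~\ref{p:step} then gives
\[
\mu_n\le C(g_n+3^{n_0-n}g_n^{1/2}),\qquad e_n\le C(g_n^2+3^{n_0-n}g_n^{3/2}).
\]
Fix $N$ large, and then $\lambda$ small. By \eqref{eq:Nstep},
\[
g_{n+N}\le g_n-g_n^2+C3^{n_0-n}g_n^{3/2}.
\]
So $g_n\le2g_{n_0}\le C\lambda^2$ for all $n\ge n_0$. Since $g_{n+1}\ge g_n/2$, we have $3^{n_0-n}=o(g_n^{1/2})$. Therefore $e_n\le Cg_n^2$ for large $n$, and $g_n=O(1/n)$.

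Now \eqref{eq:Nstep} applies with $N=[c\log n]$, and gives $g_{n+N}^{-1}-g_n^{-1}=\beta N+O(1)$. Summing over such blocks yields (II).
\end{proof}

\section{Traps and the effective diffusivity}\label{s:time}

Exit distributions do not record how long the walk stays in a bad box. We first bound the number of times it crosses an annulus.

\subsection{Crossing numbers}

Here lengths are in lattice units. Let $r_k=M^k/32$. A \emph{passage} of level $k$ around $z$ begins when the walk is in $B(z,r_k)$ and ends when it next leaves $B(z,2r_k)$. For $l>k$, let $\cN(z;k,l)$ be the supremum over starting points of the expected number of such passages begun before leaving $B(z,2r_l)$.

\begin{lem}\label{l:cross}
$\|\cN(z;k,l)\|_p\le(C_0\log M)^{l-k}$.
\end{lem}

\begin{proof}
Take $z=0$. Every passage of level $k$ begins during one of level $k+1$. By the Markov property, $\cN(0;k,l)\le\prod_{j=k}^{l-1}\cN(0;j,j+1)$. We shall bound $\cN(0;k,k+1)$ by a variable that depends only on the environment in $\{r_k/2\le|y|\le3Mr_k\}$ and has $L^{2p}$ norm at most $C_0\log M$. Such variables with indices of the same parity are independent, so the lemma follows from Cauchy--Schwarz.

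For $k=0$ we are counting visits to a point in a fixed ball. The bound $C_0\log M$ then holds deterministically for small $\lambda$. Let $k\ge1$ and $r=r_k$. Suppose that $k_z\le M^{-10}$ at level $k-1$ throughout the annulus $r\le|y|\le2Mr$. Then the barrier $\phi_+$ shows that each passage is the last with probability at least $c_0/\log M$. The probability of this event tends to one as $\lambda\to0$, uniformly in $k$. So it suffices to find a second bound, valid always, with $L^{4p}$ norm at most $C$.

For $1\le i\le k$ put $a=4r_*M^{k-i}$ and $s=s_i=r/a$. Call $y\in a\Z^2$ open if, from every point of $B(y,2a)$, the walk reaches $B(y,a/2)$ before leaving $B(y,4a)$ with probability at least $c_0$. This percolation has finite range of dependence. By the barrier $\phi_-$ at level $k-i$, a site is closed with probability at most some $\epsilon(\lambda)$, which tends to zero with $\lambda$. For $i=k$ all sites are open.

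Consider the four overlapping rectangles that form the frame $[-1.3r,1.3r]^2\setminus(-1.1r,1.1r)^2$, and the rectangle $[1.1r,2.5Mr]\times[0,0.2r]$. We count disjoint crossings as in \cite{GK}. Suppose a rectangle has fewer than $s/20$ disjoint open crossings in the long direction. By Menger's theorem and planar duality, some self-avoiding $*$-path joins its long sides and has at least half of its sites closed. This has probability at most
\[
C_0Ms\sum_{j\ge s/6}16^j\epsilon^{c_0j}\le\epsilon^{c_0s/12}.
\]
Otherwise the rectangle has an open crossing with at most $C_0Ms$ sites.

Suppose all five rectangles have such a crossing. Together these contain a circuit around $B_r$, joined to the outside of $B_{2Mr}$. Every passage comes within distance $2a$ of a site of the circuit. From there, with probability at least $e^{-Cs}$, the walk follows the open sites out of $B_{2Mr}$ without returning to $B_r$. Hence $\cN(0;k,k+1)\le e^{Cs_I}$, where $I\le k$ is the first $i$ for which the five crossings exist. Since $s_{i+1}=Ms_i$,
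\[
\E e^{4pCs_I}\le C+\sum_ie^{4pCMs_i}\,5\epsilon^{c_0s_i/12}\le C
\]
for small $\lambda$.
\end{proof}

\subsection{The clock}

Let $4M^{2n}\tau_n(x)$ be the mean duration of a step of level $n$ from $x$. Then $\tau'=M^{-2}\cT\tau$, and $\tau_n=D_n$ for simple random walk. Write
\[
\tau_n=\st_nD_n(1+h_n),\qquad\E h_n=0,
\]
with $\st_n$ deterministic. Thus $\st_0=1$ and $h_0=0$.

\begin{prop}\label{p:time}
$\||h_n|_0\|_q=O(n^{-1/2})$, and $\st_n=\st_\infty+O(1/n)$ for some $\st_\infty>0$.
\end{prop}

The constant in Theorem~\ref{t:global} will be $\bar a=1/(2\st_\infty)$.

\begin{proof}
\emph{Step 1: exit times.} Assume inductively that $\||h_k|_0\|_q\le1$ for $k\le n$, and that $\st_{k+1}\ge\st_k/2$ for $k<n$. Let $M^{2n}\st_n\mathsf T$ be the largest mean exit time from the lattice ball $B(0,3M^{n+1})$. For $0\le j\le n$, cover this ball by $O(M^{2j+2})$ balls $B(z,r_{n-j})$. A step of level $n-j$ started in $B(z,r_{n-j})$ ends outside $B(z,2r_{n-j})$, so its duration bounds that of a passage. Hence
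\[
\mathsf T\le C2^j\max_z\cN(z;n-j,n+2)\cdot\operatorname*{avg}_{z'\in\Z^2\cap B(0,4M^{j+1})}(1+|h_{n-j}|_{z'}).
\]
By Lemma~\ref{l:cross}, the factor in front of the average has $L^p$ norm at most $CM^{j/10}$. By Rosenthal's inequality, the average exceeds $3$ with probability at most $CM^{-jq}$. It equals $1$ if $j=n$. Given $s\ge1$, take $j=\min\{n,\lceil5\log_Ms\rceil\}$. We get $\P(\mathsf T>s)\le Cs^{-5q}$, so $\|\mathsf T\|_{2q}\le C$.

\emph{Step 2: fluctuations.} Define $h^+$ by $D'(1+h^+)=M^{-2}\cT[D(1+h)]$. With $r_n=\E h^+$,
\[
\st_{n+1}/\st_n=1+r_n,\qquad1+h^+=(1+r_n)(1+h_{n+1}).
\]
We claim that
\[
|h^+|_0\le C_0M^{-2}|\bar\cT h|_0+M^{-1}|h|^*+Ck^*(1+\mathsf T).
\]
If $k^*\le M^{-10}$, this follows from \eqref{eq:res} and \eqref{eq:G1}. Otherwise use $G\tau=\tau+PG\tau$ on $B_{M/2}$, together with $G\tau\le\st_n\mathsf T$. Lemma~\ref{l:lin}(c) and Step 1 now give
\[
\||h^+|_0\|_q\le\tfrac18\||h_n|_0\|_q+C\delta_n,\qquad\||h_{n+1}|_0\|_q\le\tfrac12\||h_n|_0\|_q+C\delta_n.
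\]
This closes the induction and, by \eqref{eq:sizes}, proves the first assertion.

Put $U_n=(K_n,h_n)$ and $U^+=(K_{n+1},h^+)$. Expand by \eqref{eq:res} on $\{k^*\le M^{-10}\}$, and use H\"older's inequality on the complement. Locally, in $L^4$,
\begin{equation}\label{eq:Uexp}
U^+=\cL_1U_n+\cL_2U_n+\cL_3U_n+O(n^{-2}),
\end{equation}
where $\cL_j$ now denotes the bounded local term of degree $j$. By \eqref{eq:sizes}, $\E U_n=O(1/n)$, and so $r_n=O(1/n)$. In the norm $|K|_z+M^{-10}|h|_z$, the map $\cL_1$ satisfies Lemma~\ref{l:lin}(b). So the recursion for $\kappa$ also applies to $U_n$, with source $O(n^{-2})$. Thus bounded local cubic forms in $U_n$ have expectation $O(n^{-2})$.

\emph{Step 3: the mean.} The bound $r_n=O(1/n)$ is not summable. We show that $r_n$ telescopes. On the torus put
\[
\Psi_R(K,h)=\log(\sd/D)-\log m(1+h).
\]
By \eqref{eq:invar}, $\Psi_{MR}(U)=\Psi_R(U^+)$ for small $U$. The terms of degree one and two therefore satisfy
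\begin{equation}\label{eq:Psi}
\Psi^1_{MR}(U)=\Psi^1_R(\cL_1U),\qquad\Psi^2_{MR}(U)=\Psi^1_R(\cL_2U)+\Psi^2_R(\cL_1U).
\end{equation}
These are polynomial identities, so they hold for all $U$.

Evaluate them in the periodized environment, take expectations, and let $R\to\infty$. The expectation of $\Psi_R^1$ does not depend on $R$; call it $A_1$. The nonlocal terms of $\Psi_R^2$ are products of two averages, the sum \eqref{eq:d2}, and the sum $\sum\gamma(\xi)\hat\sigma(-\xi,\xi)\hat h(\xi)$. In the expectation of \eqref{eq:sing}, the value of the covariance at $\xi=0$ contributes exactly zero. What remains of the two sums is a Riemann sum dominated by $Cw$. Hence $\E\Psi_R^2$ has a limit $A_2$. It is the expectation of a quadratic form in the restriction of $U$ to a fixed ball, bounded uniformly in $n$. Here we write a product of means as the expectation of a product at two distant points.

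Let $A=A_1+A_2$. By \eqref{eq:Uexp} and \eqref{eq:Psi}, $A(U^+)-A(U_n)$ is the expectation of a local cubic form plus $O(n^{-2})$. It is thus $O(n^{-2})$. Also $h^+=h_{n+1}+r_n(1+h_{n+1})$, so $A(U^+)=A(U_{n+1})-r_n+O(n^{-2})$. Therefore
\[
\log\st_{n+1}-\log\st_n=A(U_{n+1})-A(U_n)+O(n^{-2}).
\]
Since $A(U_n)=O(1/n)$, the proof is complete.
\end{proof}

\section{Local fluctuations}\label{s:loc}

\subsection{The Green function as a product}

The expected number of visits to the origin during a step of level $n$ is $\cT_{n-1}\cdots\cT_01_{\{0\}}$. This function is singular at the origin, so we smooth it at each level. Put
\[
\cS_n=\frac{D_n}{D_{n+1}}P_{n+1}^5\cT_n,\qquad\ell_0=1_{\{0\}},\qquad\ell_{n+1}=\cS_n\ell_n,\qquad Z_n=\int\ell_n.
\]
Let $\bar\ell_n$ be the same sequence for simple random walk. The operators $\cS_n$ are positive, and map functions supported in $B_8$ to functions supported in $B_7$. By \eqref{eq:cob} and induction,
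\begin{equation}\label{eq:visits}
\cT_{n-1}\cdots\cT_01_{\{0\}}=4D_n\ell_n+(1-P_n)\psi_n,
\end{equation}
with $\psi_n\ge0$ supported in $B_7$.

Let $\eta_n$ be the maximum of $k_z$ over $|z|\le M^3$ at level $n$. If $\eta_n\le M^{-10}$, then $\|\cS_n-\bar\cS_n\|\le C\eta_n$. Up to rescaling, $\bar\cT$ is convolution with a nonnegative kernel of mass $M^2D'/D$. So $\bar\cS_n$ preserves integrals, and the Fourier transform $\mathcal F$ satisfies
\[
|\mathcal F\bar\cS_n\ell(\xi)|\le|\hat\Pi_{n+1}(\xi)|^5|\mathcal F\ell(\xi/M)|.
\]
By Lemma~\ref{l:smooth}(a), $\|\bar\ell_n\|\le C$, and $\|\bar\cS_n\ell\|\les M^{-1}\|\ell\|$ when $\int\ell=0$.

Consider a nonnegative solution of $\ell_{n+1}=\cS_n\ell_n$ started with bounded $\|\ell\|/\int\ell$, and put $\epsilon_n=\|\ell_n/Z_n-\bar\ell_n\|$. As long as $\eta_n\le c$, the facts above give
\begin{equation}\label{eq:shape}
|\log(Z_{n+1}/Z_n)|\le C\eta_n,\qquad\epsilon_{n+1}\le\tfrac12\epsilon_n+C\eta_n.
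\end{equation}
For two such solutions, $\Delta_n=\|\ell_n/Z_n-\tilde\ell_n/\tilde Z_n\|$ satisfies
\begin{equation}\label{eq:forget}
\Delta_{n+1}\le\tfrac12\Delta_n,\qquad|\log(Z_{n+1}/Z_n)-\log(\tilde Z_{n+1}/\tilde Z_n)|\le C\eta_n\Delta_n.
\end{equation}

Now let $L=RM^n$ with $10/a\le R<10M/a$. The function $\sG_L(M^n\cdot,0)$ lies between the images of \eqref{eq:visits} under $G^{R-2}$ and $G^R$. For these radii, $G^\varrho(1-P)\psi_n=\psi_n$, which vanishes outside $B_7$. The same is true for simple random walk, whose Green function is of order one on $aL\le|x|\le L/2$. By \eqref{eq:res},
\begin{equation}\label{eq:GZ}
\sG_L(x,0)\asymp Z_n\qquad\text{for }aL\le|x|\le L/2,
\end{equation}
provided $\epsilon_n$ and the $k_z$ with $|z|\le2R$ are small. The constants depend on $a$. For the upper bound it is enough that $\epsilon_n$ is bounded. Applying $G^8$ to \eqref{eq:visits} also gives, for every environment,
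\begin{equation}\label{eq:ellup}
\ell_n\le C\sG_{10M^n}(0,0).
\end{equation}

\subsection{The coupling does not vanish}

\begin{prop}\label{p:nondeg}
Alternative (II) of Proposition~\ref{p:flow} holds.
\end{prop}

\begin{proof}
Assume (I). Let $u(x)$ be the $\sE_x$-expectation of the first coordinate of the exit point from $B_L$. Choose a level with $R=L/M^n\asymp L^{0.01}$. Outside an event of probability $O(L^{-100})$, we have $k_z\le R^{-2}$ on $B_{2R}$. The chain then reaches the boundary in $O(R^2)$ steps on average, each with drift $O(R^{-2})$. So
\begin{equation}\label{eq:ulin}
\sup_{B_L}|u-x_1|\le CL^{0.99}
\end{equation}
off that event, and $\E u(0)^2=o(L^2)$. We shall contradict this.

Fix $y$ with $L/5\le|y|\le L/4$. Put $\sG=\sG_L(0,y)$ and $\cE=\max_e|u(y+e)-u(y)-e\cdot e_1|$. We claim that for large $L$,
\begin{equation}\label{eq:claim}
\E\sG\ge c,\qquad\E\{\sG(\lambda+\cE)\}\le C\sqrt\lambda,
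\end{equation}
with constants that depend only on $M$. Center the construction at $y$. Let $\bar n$ be the first level such that $\eta_n\le\sqrt\lambda M^{-n/18}$ for all $n\ge\bar n$. Then $\P(\bar n=n)\le C\lambda^{p/2}M^{-np/18}$ for $n\ge1$.

We have $B(y,3L/4)\subset B_L\subset B(y,2L)$. So \eqref{eq:shape} and \eqref{eq:GZ} give $\sG\asymp1$ when $\bar n=0$. When $\bar n=n$, use \eqref{eq:ellup} to bound $\ell_n$ by a multiple of a fixed bump function, and evolve the bump. This bounds $\sG$ by $C$ times the expected number of visits to $y$ before leaving $B(y,CM^n)$. By Lemma~\ref{l:cross}, that number has $L^2$ norm at most $CM^n$.

For $\cE$ we use an excess decay iteration in the manner of \cite{AL}. Let $l_n$ be a best affine approximation of $u$ on $B(y,M^n)$ in the supremum norm, with error $M^n\cE_n$. At a level $n\ge\bar n$ we have $u=Hu$, and so $|u-\bar Hu|\le C\eta_n\operatorname{osc}u$. The operator $\bar H$ fixes affine functions. Hence Lemma~\ref{l:smooth}(b) gives
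\[
\cE_n\le\tfrac12\cE_{n+1}+C\eta_n|\nabla l_{n+1}|,\qquad|\nabla l_n-\nabla l_{n+1}|\le C(\cE_n+\cE_{n+1}).
\]
Iterate downward from \eqref{eq:ulin}. We get $\cE\le C\sqrt\lambda$ if $\bar n=0$, and $\cE\le CM^{\bar n}$ in general. Where \eqref{eq:ulin} fails we use $\cE\le CL$ and $\|\sG\|_2\le CL$. Summing over the values of $\bar n$ proves \eqref{eq:claim}.

Let $\omega^y$ be obtained by replacing $\omega(y,e)$ by $\omega(y,-e)$. It has the same law as $\omega$, and its local drift $b(y)$ is reversed. The resolvent identity gives
\begin{equation}\label{eq:flip}
u^\omega(0)-u^{\omega^y}(0)=\sG^{\omega^y}\sum_ib_i(y)\big(u^\omega(y+e_i)-u^\omega(y-e_i)\big).
\end{equation}
Changing $\omega(y,\cdot)$ multiplies the escape probability from $y$, and hence $\sG$, by $1+O(\lambda)$. It changes the increments of $u$ at $y$ by $O(\lambda)(1+\cE)$, because $0\le\sG_L(y,y)-\sG_L(y+e,y)\le5$. Let $\sG^\circ,\cE^\circ$ be computed with an independent copy of $\omega(y,\cdot)$. Then \eqref{eq:flip} equals $2\sG^\circ\big(b_1(y)+O(|b(y)|(\lambda+\cE^\circ))\big)$.

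Multiply by $b_1(y)$ and take expectations. By \eqref{eq:claim}, $\E\{u(0)b_1(y)\}\ge c\,\E b_1^2$. The variables $b_1(y)$ are orthogonal, so Bessel's inequality gives $\E u(0)^2\ge cL^2\E b_1^2$. By assumptions (ii) and (iii), $\E b_1^2>0$. This is the contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t:local}}

For $N\le2c\log n$ with $c$ small, put
\[
Y(n,N)=\log\int\cS_{n+N-1}\cdots\cS_n\bar\ell_n
\]
if $\eta_k\le k^{-2/5}$ for $n\le k\le n+N$, and $Y(n,N)=0$ otherwise. By \eqref{eq:shape}, $|Y|\le1$ and $\|Y\|_p\le CNn^{-1/2}$ for large $n$.

\begin{lem}\label{l:block}
$\E Y(n,N)=-N/n+O(1/n)$ and $\operatorname{Var}Y(n,N)=2N/n+O(\sqrt N/n)$.
\end{lem}

\begin{proof}
Periodize with $R=R_0M^N$ at level $n$. This does not change the law of $Y$. All expansions below are valid outside an event of probability $O(n^{-100})$, which we ignore. By \eqref{eq:ratio} and $m\circ P=m$, the quantity
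\[
\log\big((\text{period})^2m(\ell)\big)-\log m(1+h)-\log\st
\]
is unchanged when we move up one level and replace $\ell$ by $\cS\ell$. We compare levels $n$ and $n+N$, starting from $\ell=\bar\ell_n$.

By Proposition~\ref{p:time}, $\log\st$ changes by $O(1/n)$. At both levels, $\log m(1+h)$ has mean $O(1/n)$ and $L^2$ norm $O(n^{-1/2})$. This follows by expanding to second order, since $\E\av{KSh}=O(1/n)$ by \eqref{eq:sums}.

At level $n+N$, by \eqref{eq:shape}, the first term is $Y+R_0^2\av{KS\bar\ell}+O(1/n)$ in $L^2$. At level $n$ it is
\[
V_1+V_2-\tfrac12V_1^2+O(R^Cn^{-3/2}),\qquad V_j=R^2\av{(KS)^j\bar\ell_n}.
\]
For $j\ge1$ the functional $\ell\mapsto\E\av{(KS)^j\ell}$ is translation invariant and kills constants, so it is zero. For $c$ small we conclude that $\E Y=-\frac12\E V_1^2+O(1/n)$ and $\|Y-V_1\|_2=O(n^{-1/2})$. Finally,
\[
V_1=\sum_\xi\hat\sigma(-\xi,\xi)\frac{\mathcal F\bar\ell_n(\xi)}{1-\hat\Pi(\xi)},
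\]
where $\mathcal F\bar\ell_n(\xi)=1+O(|\xi|)$ and $|\mathcal F\bar\ell_n|\le|\hat\Pi|^5$. By \eqref{eq:sums} and alternative (II),
\[
\E V_1^2=\frac{g_n}{2\pi}\log R+O(1/n)=\frac{2N}n+O(1/n).\qedhere
\]
\end{proof}

Fix $n_1$ large. With probability close to one, $\eta_n\le n^{-2/5}$ for all $n\ge n_1$, and the $k_z$ needed for \eqref{eq:GZ} are equally small. The functions $\ell_{n_1}$ and $\bar\ell_{n_1}$ have the same finite support. By positivity, replacing the first by the second changes the later $\ell_n$, and the bounds \eqref{eq:GZ}, by a random factor that does not depend on $n$. We make this replacement.

Put $N_i=[c\log n_i]$, $n_{i+1}=n_i+N_i$ and $Y_i=Y(n_i,N_i)$. By \eqref{eq:shape} and \eqref{eq:forget}, the increment of $\log Z$ over the $i$-th block differs from $Y_i$ by $O(1/n_i)$ in $L^2$, on the event above. Inside a block, $\log Z$ varies by $o(1)$. Moreover
\[
\sum_{n_i\le n}\frac1{n_i}=O(\log\log n),\qquad\sum_{n_i\le n}\frac{N_i}{n_i}=\log n+O(1).
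\]
So these errors, and the errors in the means in Lemma~\ref{l:block}, are negligible on the scale $\sqrt{\log n}$.

The $Y_i$ are almost independent. Resample $\omega$ in the lattice ball of radius $M^{n_i-j}$, where $j\le\log_2n_i$. At levels $n_i-j$ and above, this changes only the rows of $K$ in $B_2$. By Lemma~\ref{l:lin}(b) and the power series for $K'$, the size of the change is halved at each level, as long as $\eta\le M^{-10}$ in both environments. So $Y_i$ changes by $O(2^{-j}n_i^{-1/2})$ in $L^2$.

Take $j=[\log_2n_i]$, with a fresh sample for each $i$. The new variables are $J$-dependent for a fixed $J$, and the changes are summable. Using smaller $j$ as well, we see that the covariances of non-adjacent $Y_i$ at distance at most $J$ are summable. Adjacent ones have covariance $O(\sqrt{N_i}/n_i)$, by Lemma~\ref{l:block} applied to the union of the two blocks. Thus the partial sums have variance $(2+o(1))\log n$, and $\sum_i\E|Y_i|^3<\infty$. Donsker's theorem for $J$-dependent variables gives, with $\mathsf V_k=\log(kZ_k)$,
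\[
\Big(\frac{\mathsf V_{[n^s]}}{\sqrt{2\log n}}\Big)_{0\le s\le1}\Rightarrow W
\]
in the uniform topology. Since $\log n=\log\log L+O(1)$ in \eqref{eq:GZ}, this identifies the first component in Theorem~\ref{t:local}.

For the second component, $\sG_{M^{k+1}}(0,0)-\sG_{M^k}(0,0)$ is an average of $\sG_{M^{k+1}}(\cdot,0)$ over the exit points of $B_{M^k}$. So \eqref{eq:GZ} gives $\sG_L(0,0)\asymp\sum_{k\le n}k^{-1}e^{\mathsf V_k}$, with random constants independent of $L$. The logarithm of this sum is at most $\max_k\mathsf V_k+O(\log\log n)$. It is at least $\max_k\mathsf V_k-o(\sqrt{\log n})$ in probability, as we see by summing over a dyadic interval at the maximum and using the continuity of $W$. Letting $n_1\to\infty$ completes the proof.\qed

\section{Weak convergence}\label{s:wc}

We prove Theorem~\ref{t:global}. The heuristic is that on large scales $P_n-1$ acts like $D_n(\Delta+\sqrt{g_n}\,\dot\W\cdot\nabla)$, with $g_n\approx4\pi/|\log\eps|$. The difficulty is that we control only the mean duration of a step. We get around it by changing the clock at a very coarse level and then returning to a finer one.

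Put $\sL=|\log\eps|$, $\eta=\sL^{-0.499}$ and $R_k=(\eps M^k)^{-1}$. Choose levels $n_1<n_2<n_3$ with
\[
R_{n_1}\asymp\sL,\qquad R_{n_2}\asymp\sL^{0.1},\qquad R_{n_3}\asymp\sL^{0.01}.
\]
All three are asymptotic to $\sL/\log M$. By \eqref{eq:sizes} and Proposition~\ref{p:time}, with probability tending to one we have $k_z+|h|_z\le\eta$ for all $|z|\le\sL^2$, at all levels from $n_1$ to $n_3$. Steps 1--4 take place on this event. All estimates are uniform for $x$ in a compact set.

Start the walk at $[x/\eps]$ and make $J=[R_{n_3}^3]$ steps of level $n_3$. For a level $k\le n_3$, let $S_j$ and $Y_j$ be the macroscopic time and position at which the $j$-th step of level $k$ begins. Given the past, $S_{j+1}-S_j$ has mean $4R_k^{-2}\tau_k\asymp R_k^{-2}$. It is at most the exit time from a unit ball of level $k$, which the chain leaves in $O(1)$ steps on average. By the Markov property, its second moment is $O(R_k^{-4})$. Hence
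\begin{equation}\label{eq:ren}
\sE\{e^{-R_k^2(S_{j+1}-S_j)}\mid\text{past}\}\le e^{-c}.
\end{equation}
So an interval $I$ contains on average at most $C(1+R_k^2|I|)$ of the $S_j$. Also, the $J$ steps end before time $t$ with probability at most $Ce^{-cJ}$, and we neglect this event.

Let $\varphi(s,y)=u_{\hom}(t-s,y)$. For $s<t$, let $\varphi_{s,y}$ be its Taylor polynomial at $(s,y)$ of parabolic degree two. For $s\ge t$, let $\varphi_{s,y}=0$. These polynomials solve $\partial_s\Phi+\frac12\bar a\Delta\Phi=0$. For such a polynomial $\Phi$, let $\cD_k[\Phi](y)$ be its mean increment over a step of level $k$ from $y$. Since $\bar a=1/(2\st_\infty)$,
\begin{equation}\label{eq:D}
\cD_k[\Phi](y)=R_k^{-1}b(R_ky)\cdot\nabla\Phi(y)+R_k^{-2}\Theta(R_ky):\nabla^2\Phi,
\end{equation}
where $\Theta=Q+D\big(1-\st_k(1+h)/\st_\infty\big)I$. Both $b$ and $\Theta$ are $O(\eta)$. Put
\[
A_k[S]=\sE\sum_j\cD_k[\varphi_{S_j,Y_j}](Y_j).
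\]

\emph{Step 1: $u_\eps(t,x)-u_{\hom}(t,x)=A_{n_1}[S]+O(1/\sL)$.} Extend $\varphi$ smoothly past $t$, and sum its increments over the steps of level $n_1$ that begin before $t$. There are $O(R_{n_1}^2)$ of them on average, and each has a Taylor error $O(R_{n_1}^{-3})$ on average. The last one overshoots $t$ by at most $(\sum(S_{j+1}-S_j)^2)^{1/2}$, which has mean $O(R_{n_1}^{-1})$.

\emph{Step 2: $|A_{k+1}[S]-A_k[S]|\le C\eta/R_k$.} Consider a step of level $k+1$ that begins at $(s,y)$ with $s<t$. By optional stopping, $\cD_{k+1}[\Phi](y)=\sE\sum\cD_k[\Phi](Y_j)$, where the sum is over its substeps. So this step contributes
\[
\sE\sum\cD_k[\varphi_{s,y}-\varphi_{S_j,Y_j}](Y_j)
\]
to the difference. If $S_j<t$, then by \eqref{eq:D} the summand is at most $C\eta R_k^{-1}(R_k^{-2}+S_j-s)$. The number of substeps has a geometric tail. So these terms give $C\eta R_k^{-3}$ per step, and $C\eta/R_k$ in total. Terms with $S_j\ge t$ occur in only one step of level $k+1$. By the Markov property there are $O(1)$ of them on average, and each is $O(\eta/R_k)$.

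\emph{Step 3: a new clock.} Let $\tilde S$ advance by exactly $\Delta t=4\st_\infty D_{n_2}R_{n_2}^{-2}$ at each step of level $n_2$. At that level it is $1+O(\eta)$ times the compensator of $S$. So its increments over steps of level $k\ge n_2$ obey the same two moment bounds as those of $S$. Therefore Step 2 also holds for $A_k[\tilde S]$, with $\cD_k$ unchanged. Doob's inequality gives $\sE\max|S-\tilde S|\le CR_{n_3}/R_{n_2}$.

We compare $A_{n_3}[S]$ and $A_{n_3}[\tilde S]$ term by term. The terms with $S_j,\tilde S_j<t$ differ in total by at most $C\eta J/R_{n_2}$. Every other nonzero term is $O(\eta/R_{n_3})$, and requires $|S_j-t|\le R_{n_3}^{-2}$ or $\max|S-\tilde S|>R_{n_3}^{-2}$. The expected number of such terms is at most $C(1+JR_{n_3}^3/R_{n_2})\le C$.

Going up from $n_1$ to $n_3$ with $S$, and down to $n_2$ with $\tilde S$, we obtain
\[
u_\eps(t,x)-u_{\hom}(t,x)=A_{n_2}[\tilde S]+O(\eta/R_{n_3})=A_{n_2}[\tilde S]+o(\sL^{-1/2}).
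\]

\emph{Step 4: linearization.} From now on we work at level $n_2$ and write $R=R_{n_2}$. Let $x_\eps$ be the starting point in these units. Then $A_{n_2}[\tilde S]=\sum_{j\Delta t<t}P^jF_j(x_\eps)$, where
\[
F_j(y)=R^{-1}b(y)\cdot\nabla\varphi(j\Delta t,y/R)+R^{-2}\Theta(y):\nabla^2\varphi(j\Delta t,y/R).
\]
On the region that the chain can reach, $\|F_j\|\le C\eta/R$. Since $\Pi$ is a contraction for $\|\cdot\|$, we have $\|P^j-\Pi^j\|\le Cj\eta$ there. So replacing $P$ by $\Pi$ costs $CR^3\eta^2=o(\sL^{-1/2})$. We may also drop the terms $j=0,1$.

\emph{Step 5: the central limit theorem.} What remains is linear in $b$ and $\Theta$. The part with $b$ is
\begin{equation}\label{eq:final}
R^{-1}\int\mathsf w_\eps(y/R)\cdot b(y)dy,\qquad\mathsf w_\eps(y)=\sum_{2\le j<t/\Delta t}\Pi^j(Ry-x_\eps)\nabla\varphi(j\Delta t,y),
\end{equation}
where $\Pi^j(\cdot)$ denotes the density. By Plancherel's identity and Lemma~\ref{l:smooth}(a), the $j$-th term has $L^2$ norm at most $CR^{-1}j^{-1/2}$, and the local limit theorem holds in $L^2$. Let $q_s$ be the density of $N(0,sI)$. Then
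\[
\frac{2D}{\bar a}\mathsf w_\eps\to\mathsf w_{t,x}:=\int_0^tq_{\bar as}(x-\cdot)\nabla u_{\hom}(t-s,\cdot)ds\qquad\text{in }L^2(\R^2).
\]
The field $\Theta$ has finite range of dependence, and its mean and variance are $O(1/\sL)$. So the part with $\Theta$ is $O(\sL^{-1}+R^{-1}\sL^{-1/2})$ in $L^2(\P)$.

For any $\mathsf w$, the variance of $R^{-1}\int\mathsf w(y/R)\cdot b(y)dy$ is at most $C\delta^2\|\mathsf w\|_{L^2}^2$. We may therefore approximate $\mathsf w_{t,x}$ by a smooth compactly supported $\mathsf w$. For such $\mathsf w$, the variance is $D^2g(\|\mathsf w\|_{L^2}^2+o(1))$. Since $\delta\le C\sqrt g$, Lyapunov's theorem for fields of finite range gives asymptotic normality. Finally $\sL g\to4\pi$. Hence $\sL^{1/2}$ times \eqref{eq:final} converges in law to
\[
\sqrt\pi\,\bar a\int\mathsf w_{t,x}(y)\cdot\W(dy)=v(t,x).
\]
The last step is linear in the weight. So it applies equally to finite linear combinations in $(t,x)$, and to integrals in $x$ against a test function. This proves Theorem~\ref{t:global}.\qed

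\section{Discussion}\label{s:dis}

\subsection{The environmental process}

\begin{proof}[Proof of Corollary~\ref{c:inv}]
Suppose $\mathbb Q=\mathsf m\,\P$ is invariant, and let $\mathsf m(x)$ be the density evaluated at the environment shifted by $x$. Then
\[
\mathsf m(0)=L^{-2}\sum_{L^2\le j<2L^2}\sum_x\mathsf m(x)\sP_x(X_j=0).
\]
Call a path typical if its diameter is at most $AL$ and its endpoints are at least $L/A$ apart. Typical paths contribute at most
\[
L^{-2}\sum_{L/A\le|x|\le AL}\mathsf m(x)\sG_{2AL}(x,0).
\]
This tends to zero in probability by Theorem~\ref{t:local}.

By stationarity, the mean contribution of the other paths is the average over $j$ of the $\mathbb Q\otimes\sP_0$-probability that $(X_0,\dots,X_j)$ is not typical. Its limit superior in $L$ tends to zero as $A\to\infty$. For the endpoints this follows from Theorem~\ref{t:global}. For the diameter it follows from the argument for \eqref{eq:ren}, at a level with $M^k\asymp L$. Both are statements in $\P$-probability, so they also hold under $\mathbb Q$. Hence $\mathsf m(0)=0$ almost surely, which is absurd.
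\end{proof}

So the environmental process has no stationary version equivalent to $\P$, and a martingale decomposition of the kind used in \cite{Gu} has no starting point here. For planar Dirichlet environments, the existence of an invariant density was studied in \cite{PS} by means of identities special to that model.

\subsection{Universality and what is left open}

In terms of the length scale $L$, the flow \eqref{eq:Nstep} reads $dg/d\log L\approx-g^2/4\pi$. Its solutions forget their initial value, and this is why \eqref{eq:spde} has no free parameter. The global error sees only the coupling at the largest scale. The Green function at a site collects a factor of mean one from every scale, with total logarithmic variance $\frac1{2\pi}\int g\,d\log L\approx2\log\log L$. The corresponding drift $-\log\log L$ cancels exactly the logarithm of the number of scales. This is why $\log\sG_L(0,0)$ needs no centering.

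Our results need small $\lambda$, and we do not know whether the same constants appear for every uniformly elliptic isotropic law. Theorem~\ref{t:local} concerns the Green function, and we have not proved its analogue for the heat kernel at a fixed time.

\appendix

\section{Technical lemmas}\label{s:lem}

All statements concern $\Pi=\Pi_n$ and are uniform in $n$. Put $A=\log^4M$.

\begin{lem}[Smoothing]\label{l:smooth}
(a) $|\Pi f(x)-\Pi f(y)|\le A|x-y|\sup|f|$. On $[-\pi M^n,\pi M^n]^2$ we have $|\hat\Pi(\xi)|\le C_0A/|\xi|$. Moreover $0\le\hat\Pi\le e^{-c_0|\xi|^2}$ for $|\xi|\le1$, and $\hat\Pi\le1-c_0A^{-2}$ for $|\xi|\ge1$. If $n\ge1$, the last bound holds for $|\hat\Pi|$.

(b) Let $1\le r\le M$, $w=\Pi w$ on $B_r$, and $|w|\le1$ on $B_{r+1}$. There is a smooth $\tilde w$ on $\R^2$ with $|\nabla^j\tilde w|\le C_0(\log M)^{j+2}r^{-j}$ for $j\le20$, such that $w-\tilde w$ has Lipschitz norm $\les r^{-20}$ on $B_{0.9r}$. Also $|\Delta\tilde w|\les r^{-3}$ on $\Lambda_n\cap B_{r/2}$.
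\end{lem}

\begin{proof}
We use induction on $n$. Part (a) is clear for $n=0$.

Assume (a). In (b) we can take $\tilde w=0$ if $r\le\log^{10}M$. Otherwise let $k=[r^2/\log^2M]$, and define $\tilde w$ on $\R^2$ as the inverse Fourier integral of
\[
\hat\Pi^{30}\Big(\frac{1+\hat\Pi}2\Big)^k\mathcal F(w1_{B_{r+1}}).
\]
By (a), $|\nabla^j\tilde w|\le C_0r^2k^{-1-j/2}$, the frequencies $|\xi|\ge1$ being negligible. By Azuma's inequality, in $k+30$ steps the chain moves a distance $r/20$ with probability at most $C_0e^{-c_0\log^2M}$. This bounds $w-\tilde w$, and one of the factors $\Pi$ upgrades the bound to the Lipschitz norm. The bound on $\Delta\tilde w$ follows from $(\Pi-1)\tilde w=D\Delta\tilde w+O(|\nabla^4\tilde w|)$.

Now apply (b) to $\bar H_cf$. It shows that $\Pi_{n+1}f$ has Lipschitz constant at most $C_0\log^3M\sup|f|\le A\sup|f|$. Taking $f=e^{i\xi\cdot x}$ and neighboring points gives $|\hat\Pi_{n+1}|\le C_0A/|\xi|$. The bound for $|\xi|\le1$ follows from the covariance. For $1\le|\xi|\le2C_0A$, use
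\[
1-\hat\Pi^2(j\xi)\le j^2(1-\hat\Pi^2(\xi))
\]
with an integer $j$ such that $2C_0A\le j|\xi|\le4C_0A$.
\end{proof}

\begin{lem}[Dirichlet problem]\label{l:green}
(a) $\bar G1\le C_0M^2$ and $\bar G1_{B(z,20)}\les1$. The density $\Gamma(x,y)$ of $\bar G$ is symmetric, and $\Gamma(x,y)\les d(y)/M$ if $|x|\le M/4$ and $|x-y|\ge4$.

(b) Let $\|f(M\cdot)\|\le1$ and $\bar w=\bar Hf$. Then $|\bar w-f|\le C_0(d/M)^\alpha$. For any absolute constant $r$, $\|\bar w-\bar w(y)\|_{B(y,r)}\les\nu(y)$.
\end{lem}

\begin{proof}
We first show that the chain started at $y$ travels a distance $s$ before being stopped with probability at most $C_0d(y)/s$. We may assume $s\ge10d(y)$ and $|y|\le M/2+1$. Let $u$ be the distance to the tangent line of $\partial B_{M/2+2}$ nearest to $y$. Let $v$ be the coordinate along that line, measured from $y$. Then $v^2-u^2+4su$ is a martingale that starts below $12sd(y)$. It is nonnegative until $\max\{u,|v|\}\ge s/2$, and at that time it is at least $s^2/4$. This proves the claim.

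Integrating this tail against $s^{\alpha-1}ds$ gives the first bound in (b). The second follows from Lemma~\ref{l:smooth}(b) when $d(y)$ is large. When $d(y)$ is bounded, it follows from the equation for $\bar w$ and Lemma~\ref{l:smooth}(a).

For (a), the martingale $|Y_j|^2-4Dj$ gives $\bar G1\le C_0M^2$. So times beyond $M^3$ are negligible. Esseen's concentration inequality gives $\Pi^j1_{B(z,20)}\le C_0/j$, hence $\bar G1_{B(z,20)}\les1$. Symmetry is clear from $\bar G=\sum_j(\chi\Pi)^j\chi$. Finally $\Gamma(x,y)=\Pi^3\Gamma(\cdot,y)(x)$, and $\Pi^3$ has density $\les1$. So $\Gamma(x,y)\les\bar G1_{B(x,3)}(y)$, which is $\les d(y)/M$ by the claim.
\end{proof}

\begin{lem}[Barriers]\label{l:bar}
Let $\phi_\pm(y)=\pm\log|y|+1/|y|$. There is an absolute integer $r_*\ge10$ with the following property. Suppose $|y|\le M^2$ and $|K|_z\le M^{-10}$ at a point $z\in\Z^2$ nearest to $y$. Then $(P-1)|\cdot|^2(y)\ge c_0$. If also $|y|\ge r_*$, then $(P-1)\phi_\pm(y)\ge0$.
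\end{lem}

\begin{proof}
We have $(\Pi-1)|y|^2=4D$ and $(\Pi-1)\phi_\pm=D|y|^{-3}+O(|y|^{-4})$. The contributions of $K$ are $O(M^{-8})$ and $O(M^{-10}/|y|)$ respectively.
\end{proof}

\end{document}
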